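\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remk}{Remark}[section]

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\mathbf e}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[A dynamic characterization of quasiconvexity]{Convex integration for elastodynamics: a dynamic characterization of the quasiconvex envelope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider elastodynamics with a stored energy $W$ that is arbitrary on bounded sets and has a generic even, self-similar behavior at infinity. We prove that the infimum of the energies reached by Lipschitz entropy solutions starting at rest from a homogeneous deformation $Ax$ is the quasiconvex envelope $W^{qc}(A)$. The rest state is the only entropy solution with its data if and only if $W$ is quasiconvex at $A$. The proof uses special $T_N$-configurations that are compatible with the local conservation of energy.
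\end{abstract}

\maketitle

\section{Introduction}

Fix integers $m\ge1$ and $n\ge 2$, write $\M=\M^{m\times n}$ for the real $m\times n$ matrices, and let $\TT^n=\R^n/\mathbb Z^n$. For a stored energy $W\in C^2(\M)$, the Cauchy problem of elastodynamics is
\begin{equation}\label{ivp}
u_{tt}=\dv DW(Du),\qquad u(\cdot,0)=u_0,\quad u_t(\cdot,0)=v_0 .
\end{equation}
We work in the periodic setting: for some $A\in\M$, the $\R^m$-valued maps $u-Ax$, $u_0-Ax$ and $v_0$ are $\mathbb Z^n$-periodic in $x$. Put $E=\frac12|u_t|^2+W(Du)$ and $E_0=\frac12|v_0|^2+W(Du_0)$. A Lipschitz map $u$ with $u(\cdot,0)=u_0$ is an {\em entropy solution} on $(0,T)$ if
\begin{gather}
\int_0^T\!\!\int_{\TT^n}\big(u_t\cdot\phi_t-DW(Du):D\phi\big)+\int_{\TT^n}v_0\cdot\phi(\cdot,0)=0,\label{weak}\\
\int_0^T\!\!\int_{\TT^n}\big(E\psi_t-DW(Du)^Tu_t\cdot D\psi\big)+\int_{\TT^n}E_0\,\psi(\cdot,0)\ge0\label{entropy}
\end{gather}
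for all smooth $\phi$ and $\psi\ge0$ with compact support in $\TT^n\times[0,T)$. It is {\em conservative} if equality always holds in (\ref{entropy}).

The static theory is governed by the {\em quasiconvex envelope}
\begin{equation}\label{qc}
W^{qc}(A)=\inf\Big\{\int_{\TT^n}W(A+D\varphi)\,dx:\ \varphi\in C^\infty(\TT^n;\R^m)\Big\};
\end{equation}
one says that $W$ is {\em quasiconvex at $A$} if $W^{qc}(A)=W(A)$ (see Morrey \cite{Mo} and Dacorogna \cite{D}). The local theory of classical solutions to (\ref{ivp}), on the other hand, involves only the {\em Legendre-Hadamard condition}. This is the positivity of the symmetric $m\times m$ matrices $\A_W(X,\xi)$ defined by
\[
\A_W(X,\xi)a\cdot a=D^2W(X)[a\otimes\xi,a\otimes\xi],\qquad |\xi|=1 .
\]
By \v Sver\'ak's example \cite{Sv}, this condition does not imply quasiconvexity when $m\ge3$. It is therefore natural to ask whether the dynamics can detect quasiconvexity.

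The known connections are {\em weak-strong uniqueness} theorems, which state that a classical solution is the only entropy solution with its data. Such theorems hold for uniformly convex $W$ (Dafermos \cite{Da1}) and for strongly polyconvex $W$ (see Demoulini, Stuart \& Tzavaras \cite{DST}). Under the Legendre-Hadamard condition alone, Dafermos \cite{Da2} proved uniqueness among solutions of small local oscillation. Koumatos \& Spirito \cite{KS} removed this restriction for strongly quasiconvex $W$; see also Koumatos \& Vikelis \cite{KV}. These results give sufficient conditions and leave open whether quasiconvexity is necessary.

In the opposite direction, convex integration has produced nonunique weak solutions for one-dimensional nonconvex energies (Kim \& Koh \cite{KK}) and for energies satisfying a null condition (Mao \& Qu \cite{MQ}). Krupa \cite{Kr} recently found a $T_6$-configuration for a $p$-system with strictly convex energy, and used it to construct nonunique entropy solutions from Riemann data. These constructions do not involve the envelope (\ref{qc}).

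The purpose of this paper is to prove that quasiconvexity is necessary, under a hypothesis that concerns only the behavior of $W$ at infinity. Fix $p>1$ and let $\HH$ be the set of $H\in C^2(\M\setminus\{0\})$ such that
\[
H(X)>0,\qquad H(-X)=H(X),\qquad H(2X)=2^pH(X),
\]
with the $C^2$ norm on $\{1\le|X|\le2\}$. We call $W\in C^2(\M)$ {\em asymptotic to} $H\in\HH$ if $|D^j(W-H)(X)|=o(|X|^{p-j})$ as $|X|\to\infty$ for $j=0,1,2$.

\begin{thm}\label{thm-1}
There is an open and dense set $\HH_0\subset\HH$ with the following property. Let $W$ be asymptotic to a member of $\HH_0$, let $A\in\M$ and $T>0$, and consider $(\ref{ivp})$ with $u_0=Ax$ and $v_0=0$.
\begin{itemize}
\item[(a)] For every continuous nonincreasing $e\colon[0,T]\to(W^{qc}(A),W(A)]$ there are infinitely many entropy solutions with $\int_{\TT^n}E\,dx=e(t)$ for a.e.\ $t$. They are conservative if $e\equiv W(A)$.
\item[(b)] The infimum of $\frac1T\int_0^T\!\int_{\TT^n}E$ over all entropy solutions is $W^{qc}(A)$.
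\item[(c)] The rest state $u\equiv Ax$ is the only entropy solution if and only if $W$ is quasiconvex at $A$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm-2}
Let $W$ be as in Theorem $\ref{thm-1}$, and let $u_0,v_0$ be smooth with $W^{qc}(Du_0(x))<W(Du_0(x))$ for all $x$. Then, for some $T>0$, problem $(\ref{ivp})$ has infinitely many conservative entropy solutions on $(0,T)$.
\end{thm}

No convexity or hyperbolicity is assumed, and $W$ is arbitrary on any given ball. Thus Theorem \ref{thm-2} is also an existence theorem for multiwell energies. The class also contains non-quasiconvex energies that satisfy the Legendre-Hadamard condition uniformly (Remark \ref{rem-sv}), so the restriction on the oscillation in \cite{Da2} cannot be dropped for Lipschitz solutions. We do not treat every $H\in\HH$, nor frame-indifferent energies (Remark \ref{rem-fi}). The data are attained in the usual sense (\ref{weak})--(\ref{entropy}); we do not claim that $(Du,u_t)$ is strongly continuous at $t=0$.

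The method follows an idea of Yan \cite{Y} for gradient flows, which builds on M\"uller \& \v Sver\'ak \cite{MS} and Sz\'ekelyhidi \cite{Sz}. One first finds a $T_N$-configuration obeying the extra constraints of the evolution equation. One then fits an energy to it, and perturbs the Hessians at its points to obtain an open set of subsolutions. Here the extra constraint is the energy balance, as in \cite{KMS,Kr}, and the configuration is a degenerate one in the sense of Kirchheim \cite{Ki}. The use of subsolutions and of Baire's theorem follows \cite{Ki} and De Lellis \& Sz\'ekelyhidi \cite{DS}.

There are two new points. First, such configurations can be created by a $C^2$-small perturbation of any $H\in\HH$ (Propositions \ref{pro-quad} and \ref{pro-dense}). Second, once they are present at all large scales, almost minimizers of (\ref{qc}) can be inserted into subsolutions without violating the energy balance (Proposition \ref{pro-low}).

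\section{The relaxed distance and the open set $\Sigma_F$}

Let $Z=\M\times\R^m\times\M\times\R\times\R^n$, with elements $z=(X,v,S,e,q)$. For $F\in C^2(\M)$, let $K_F\subset Z$ be the closed set of all points
\[
k_F(X,v)=\big(X,\ v,\ DF(X),\ F(X)+\tfrac12|v|^2,\ DF(X)^Tv\big).
\]
A {\em box} is a product of $n+1$ bounded open intervals. For a box $\Omega$, let $\T(\Omega)$ be the space of fields $\zeta=(D\varphi,\varphi_t,B,\eta,g)$ such that $\varphi,B,\eta,g$ are smooth, have compact support in $\Omega$, and satisfy
\begin{equation}\label{linear}
\varphi_{tt}=\dv B,\qquad \eta_t=\dv g .
\end{equation}
Testing (\ref{linear}) with affine functions shows that $\int_\Omega\zeta=0$ and that $\int\eta\,dx=0$ for all $t$. Translations and dilations of $(x,t)$ preserve these spaces.

The {\em wave cone} $\Lambda$ consists of the vectors
\begin{equation}\label{cone}
(a\otimes\xi,\tau a,B,\eta,g)\quad\mbox{with}\quad |\xi|=1,\ \ \tau\in\R,\ \ B\xi=\tau^2a,\ \ g\cdot\xi=\tau\eta,
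\end{equation}
together with all vectors $(0,0,B,0,g)$. For the latter we put $\xi=0$, $\tau=1$.

A {\em pattern} is a field on $\R^{n+1}$ of the form
\begin{equation}\label{potential}
\pi=\big(D\dv\Psi,\ \dv\Psi_t,\ \Psi_{tt}+\dv\Xi,\ \dv\Theta,\ \Theta_t+\dv\Upsilon\big).
\end{equation}
Here the potentials $\Psi_{ij},\Xi_{ijl},\Theta_j,\Upsilon_{jl}$ are smooth and bounded with all their derivatives, $\Xi$ and $\Upsilon$ are skew in $j,l$, and $\dv$ acts on the last index.

\begin{lem}\label{lem-pattern}
{\rm(a)} If $\pi$ is a pattern and $\chi\in C_c^\infty(\Omega)$, there are $\zeta_\nu\in\T(\Omega)$ with $\zeta_\nu-\chi\,\pi(\nu x,\nu t)\to0$ uniformly as $\nu\to\infty$.

{\rm(b)} If $\lambda\in\Lambda$ and $f$ is smooth and periodic, then $f''(\xi\cdot x+\tau t)\lambda$ is a pattern.

{\rm(c)} If $\varphi,S,\eta$ are smooth on $\TT^n$, have mean zero, and $\dv S=0$, then $(D\varphi,0,S,\eta,0)$ is a pattern.
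\end{lem}

\begin{proof}
For (a), insert $\chi\cdot(\nu^{-2}\Psi,\nu^{-1}\Xi,\nu^{-1}\Theta,\nu^{-1}\Upsilon)(\nu x,\nu t)$ into (\ref{potential}). The result satisfies (\ref{linear}), and the terms containing derivatives of $\chi$ are $O(1/\nu)$.

For (b) with $\lambda$ as in (\ref{cone}), take
\[
\Psi=fa\otimes\xi,\quad \Xi_{ijl}=f'(B_{ij}\xi_l-B_{il}\xi_j),\quad \Theta=f'\eta\xi,\quad \Upsilon_{jl}=f'(g_j\xi_l-g_l\xi_j).
\]
For $\lambda=(0,0,B,0,g)$, take $\Psi=fB$, $\Theta=f'g$, and $\Xi=0$, $\Upsilon=0$.

For (c), take $\Psi=D\Delta^{-1}\varphi$, $\Xi_{ijl}=\Delta^{-1}(\partial_lS_{ij}-\partial_jS_{il})$, $\Theta=D\Delta^{-1}\eta$ and $\Upsilon=0$.
\end{proof}

\begin{defn}
For a bounded open set $U\subset Z$ and $z\in U$, let
\[
\Phi_U(z)=\inf\frac1{|\Omega|}\int_\Omega\dist(z+\zeta,K_F),
\]
the infimum being over all boxes $\Omega$ and all $\zeta\in\T(\Omega)$ such that $z+\zeta$ takes values in $U$. We call $U$ {\em reducible} if $\Phi_U\equiv0$. The union of all reducible sets is denoted by $\Sigma_F$.
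\end{defn}

A cube can be almost filled with finitely many disjoint small copies of any box, so it suffices to use cubes in this definition. Note also that $\Phi_{U'}\le\Phi_U$ on $U$ if $U\subset U'$.

\begin{lem}\label{lem-phi}
{\rm(a)} $\Phi_U$ is upper semicontinuous and $\Phi_U\le\dist(\cdot,K_F)$.

{\rm(b)} If $\bar z\colon\Omega\to U$ is continuous, there are $\zeta_j\in\T(\Omega)$ such that $\bar z+\zeta_j$ takes values in $U$, $\zeta_j\rightharpoonup0$ in $L^2$, and
\[
\limsup_{j\to\infty}\int_\Omega\dist(\bar z+\zeta_j,K_F)\le\int_\Omega\Phi_U(\bar z).
\]

{\rm(c)} $\Phi_U(z)\le\frac1{|\Omega|}\int_\Omega\Phi_U(z+\zeta)$ if $\zeta\in\T(\Omega)$ and $z+\zeta$ takes values in $U$.

{\rm(d)} $\Phi_U$ is convex on every segment in $U$ with direction in $\Lambda$.
\end{lem}

\begin{proof}
(a) A competitor $\zeta$ for $z$ has compact range, so it is a competitor for all nearby points. For the bound, take $\zeta=0$.

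(b) Fix $\delta>0$. Given a Lebesgue point $y$ of $\Phi_U(\bar z)$, choose a nearly optimal competitor for $\bar z(y)$ on a cube. On every small enough cube $Q$ centered at $y$, its rescaled copy $\zeta$ keeps $\bar z+\zeta$ in $U$ and satisfies
\[
\int_Q\dist(\bar z+\zeta,K_F)\le\int_Q(\Phi_U(\bar z)+\delta).
\]
By Vitali's theorem, finitely many disjoint such cubes of side less than $\delta$ cover $\Omega$ up to measure $\delta$. The sum of the corresponding fields is bounded independently of $\delta$ and has mean zero on each cube. Hence it tends weakly to $0$ as $\delta\to0$.

(c) Apply (b) to $\bar z=z+\zeta$.

(d) Let $z=\theta z_1+(1-\theta)z_2$ with $\lambda=z_1-z_2\in\Lambda$ and $[z_1,z_2]\subset U$. Let $f''$ be a slight mollification of the periodic step function that equals $1-\theta$ and $-\theta$ on fractions $\theta$ and $1-\theta$ of the period. Apply Lemma \ref{lem-pattern}(a),(b) with a cutoff $0\le\chi\le1$ equal to $1$ on most of $\Omega$. For large $\nu$, the field $z+\zeta_\nu$ takes values in $U$, and it is close to $z_1$ and $z_2$ on fractions of $\Omega$ close to $\theta$ and $1-\theta$. Now use (c) and (a).
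\end{proof}

\begin{lem}\label{lem-sigma}
{\rm(a)} $\Sigma_F$ is open, and each of its compact subsets lies in a reducible set.

{\rm(b)} If $z_1,z_2\in\Sigma_F$ and $z_1-z_2\in\Lambda$, then $[z_1,z_2]\subset\Sigma_F$.

{\rm(c)} Each of the following maps takes $\Sigma_F$ onto $\Sigma_{\tilde F}$:
\begin{itemize}
\item[(i)] $z\mapsto(X,v+c,S,e+c\cdot v+\frac12|c|^2,q+S^Tc)$, with $\tilde F=F$;
\item[(ii)] $z\mapsto(X,-v,S,e,-q)$, with $\tilde F=F$;
\item[(iii)] $z\mapsto(-X,-v,-S,e,q)$, with $\tilde F(X)=F(-X)$;
\item[(iv)] $z\mapsto(X+X_0,v,S+S_0,e+e_0+S_0:X,q+S_0^Tv)$, with\\ $\tilde F(X_0+X)=e_0+S_0:X+F(X)$;
\item[(v)] $z\mapsto(RX,\mu^{1/2}v,\mu R^{-1}S,\mu e,\mu^{3/2}R^{-1}q)$, with $\tilde F(X)=\mu F(X/R)$,\\ where $\mu,R>0$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) holds because finite unions of reducible sets are reducible.

For (b), take a reducible set $V$ containing balls of radius $r$ about $z_1$ and $z_2$, and let $U=V\cup\bigcup_{|y|<r}[z_1+y,z_2+y]$. Then $\Phi_U\equiv0$ by Lemma \ref{lem-phi}(d).

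Each map in (c) is an affine bijection taking $K_F$ onto $K_{\tilde F}$. Its linear part preserves (\ref{linear}), after replacing $t$ by $-t$ in (ii) and by $\mu^{1/2}t/R$ in (v).
\end{proof}

\begin{pro}\label{pro-exact}
Let $\bar z\colon\bar\Omega\to\Sigma_F$ be continuous. Then there are weak limits $\zeta=(D\varphi,\varphi_t,B,\eta,g)$ of uniformly bounded sequences in $\T(\Omega)$ such that $\bar z+\zeta\in K_F$ a.e.\ in $\Omega$. Infinitely many different Lipschitz maps $\varphi$, all vanishing on $\partial\Omega$, arise in this way.
\end{pro}

\begin{proof}
Let $U$ be a reducible set containing the range of $\bar z$. Let $\mathcal X_0$ be the set of $\zeta\in\T(\Omega)$ for which $\bar z+\zeta$ takes values in $U$. Its weak closure $\mathcal X$ in $L^2$ is compact and metrizable. The $L^2$ norm is lower semicontinuous on $\mathcal X$, so by Baire's theorem its points of continuity are dense.

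Let $\zeta$ be such a point. By Lemma \ref{lem-phi}(b) and a diagonal argument, there are $\zeta_j\in\mathcal X_0$ with $\zeta_j\rightharpoonup\zeta$ and $\int_\Omega\dist(\bar z+\zeta_j,K_F)\to0$. The norms converge, so $\zeta_j\to\zeta$ strongly, and $\bar z+\zeta\in K_F$ a.e.

If these points gave only finitely many $\varphi$, then by density so would all of $\mathcal X$. This is impossible, since $\mathcal X_0$ contains all small multiples of every element of $\T(\Omega)$.
\end{proof}

\section{Special $T_N$-configurations supported by a nearly quadratic function}

\begin{defn}
A point $k=k_F(X',v')$ is a {\em regular endpoint} of $z\in Z$ if $k-z$ has the form (\ref{cone}) with
\begin{equation}\label{regular}
\det\big(\A_F(X',\xi)-\tau^2I\big)\ne0,\qquad \vartheta:=\eta-\tau v'\cdot a-DF(X')\xi\cdot a\ne0 .
\end{equation}
A {\em special $T_N$-configuration with center $z$} is a family of $N$ regular endpoints of $z$ whose convex hull contains $z$ in its interior.
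\end{defn}

For fixed $k$, the number $\vartheta$ is linear in $k-z$. Hence a regular endpoint $k$ of $z$ is also a regular endpoint of $k+\theta(z-k)$ for every $\theta>0$. For a compact set $\Gamma\subset\M$ we write $\|F\|_\Gamma=\max_\Gamma(|F|+|DF|+|D^2F|)$.

\begin{lem}\label{lem-ift}
Let $k=k_F(X',v')$ be a regular endpoint of $z$, and let $\Gamma$ be a compact neighborhood of $X'$. If $\|\tilde F-F\|_\Gamma+|\tilde z-z|$ is small, then $\tilde z$ has a regular endpoint $\tilde k\in K_{\tilde F}$, and $\tilde k\to k$ as this quantity tends to $0$.
\end{lem}

\begin{proof}
Keep $\xi$ fixed, and regard $X'=X+a\otimes\xi$ and $v'=v+\tau a$ as functions of $(a,\tau)$. The relations in (\ref{cone}) for $k_F(X',v')-z$ read $G_1=0$, $G_2=0$, where
\begin{align*}
G_1&=DF(X')\xi-S\xi-\tau^2a,\\
G_2&=\tau\big(F(X')+\tfrac12|v'|^2-e\big)-v'\cdot DF(X')\xi+q\cdot\xi .
\end{align*}
With $P=\A_F(X',\xi)-\tau^2I$, we compute
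\[
\frac{\partial(G_1,G_2)}{\partial(a,\tau)}=\begin{pmatrix}P&-2\tau a\\-(Pv')^T&\vartheta+2\tau v'\cdot a\end{pmatrix}.
\]
Adding $(v')^T$ times the first block row to the last row shows that the determinant is $\vartheta\det P\ne0$. The map $(G_1,G_2)$ and this Jacobian depend continuously on $(a,\tau,z)$ and on $F$ in the norm $\|\cdot\|_\Gamma$. The implicit function theorem therefore applies, and (\ref{regular}) persists by continuity.
\end{proof}

\begin{defn}
Let $F$ be $C^2$ near a compact set $\Gamma\subset\M$. A point $z$ is {\em stable for $F$ on $\Gamma$} if there is $\rho>0$ such that $B_\rho(z)\subset\Sigma_{\tilde F}$ for all $\tilde F\in C^2(\M)$ with $\|\tilde F-F\|_\Gamma<\rho$.
\end{defn}

\begin{lem}\label{lem-star}
The center $z^*$ of a special $T_N$-configuration $k_1,\dots,k_N\in K_F$ is stable for $F$ on every compact neighborhood $\Gamma$ of the $X$-components of $k_1,\dots,k_N$.
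\end{lem}

\begin{proof}
Let $M>\max_j|k_j|$. By Lemma \ref{lem-ift} there is $\rho>0$ with the following property. If $\|\tilde F-F\|_\Gamma<\rho$, then every $z\in O=B_\rho(z^*)$ lies in the convex hull of $N$ of its regular endpoints $k_j(z)\in K_{\tilde F}\cap B_M(0)$. Fix such an $\tilde F$ and define
\[
U=\{k+\theta(z-k):\ z\in O,\ 0<\theta\le1,\ k\in K_{\tilde F}\cap B_M(0)\mbox{ a regular endpoint of }z\}.
\]
This set is bounded and contains $O$. It is also open. Indeed, if $y'$ is near $y=k+\theta(z-k)$, then $y'$ has a regular endpoint $k'$ near $k$ by Lemma \ref{lem-ift}. This $k'$ is a regular endpoint of $z'=k'+(y'-k')/\theta$, which is near $z$ and hence lies in $O$.

It remains to show that $U$ is reducible. Let $z=\sum_j\mu_jk_j(z)\in O$ with $\mu_j\ge0$ and $\sum_j\mu_j=1$. For small $\delta,\epsilon>0$, put $C_j=(1-\delta)(k_j(z)-z)\in\Lambda$ and
\[
P_0=z,\qquad P_j=P_{j-1}+\epsilon\mu_jC_j,\qquad Y_j=P_{j-1}+C_j .
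\]
Then $P_N=z$ and $P_j=(1-\epsilon\mu_j)P_{j-1}+\epsilon\mu_jY_j$. The compact segments $[z,z+C_j]$ lie in $U$, and so do the segments $[P_{j-1},Y_j]$ if $\epsilon$ is small. Applying Lemma \ref{lem-phi}(d) $N$ times gives
\[
\Phi_U(z)\le\kappa\,\Phi_U(z)+(1-\kappa)\max_j\Phi_U(Y_j),\qquad \kappa=\prod_j(1-\epsilon\mu_j)<1 .
\]
Thus $\Phi_U(z)\le\max_j|Y_j-k_j(z)|\le C(\delta+\epsilon)$, and so $\Phi_U=0$ on $O$. On each segment $(k,z]$ in the definition of $U$, the function $\Phi_U$ is convex, vanishes at $z$, and tends to $0$ at $k$. Hence $\Phi_U\equiv0$.
\end{proof}

We now construct a configuration near a family of linear waves and fit a function to it.

\begin{pro}\label{pro-quad}
Let $Q(X)=\frac12LX:X$ with $L$ symmetric, and suppose that $\A_Q(0,\xi_0)$ has a positive eigenvalue for some unit vector $\xi_0$. Then there are $\gamma\in\R^n$ and $r_0>0$ with the following property. For every $\epsilon>0$ there is $b\in C_c^\infty(B_{r_0}(0))$ with $\|b\|_{C^2}<\epsilon$ such that $z^*=(0,0,0,1,\gamma)$ is stable for $Q+b$ on $\bar B_{r_0}(0)$.
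\end{pro}

\begin{proof}
Let $S_0=L(a_0\otimes\xi_0)$ satisfy $S_0\xi_0=\tau_0^2a_0$, with $\tau_0>0$ and $\tau_0|a_0|=1$. Set $\gamma=\tau_0S_0^Ta_0$, so that $\gamma\cdot\xi_0=\tau_0$. For $\omega=(S,\xi,\tau)$ with $S\in\M$, $|\xi|=1$ and $\tau>0$, define
\[
a=\tau^{-2}S\xi,\qquad q=\tau S^Ta,\qquad e=1+\tau^{-1}(q-\gamma)\cdot\xi,
\]
and
\[
o(\omega)=(a\otimes\xi,\tau a,S),\qquad y(\omega)=(e-1,q-\gamma).
\]
The two points $k^\pm(\omega)=(\pm o(\omega),e,q)$ differ from $z^*$ by vectors of the form (\ref{cone}). For $\omega_r=(rS_0,\xi_0,\tau_0)$ we have
\begin{equation}\label{base}
k^\pm(\omega_r)=k_Q(\pm ra_0\otimes\xi_0,\pm r\tau_0a_0),\qquad y(\omega_r)=(r^2-1)(1,\gamma).
\end{equation}

We need two facts about $y$ and $o$. First, $y$ is a submersion at $\omega_r$ if $0<r\ne1$. Indeed, varying $r$ moves $y$ in the direction $(1,\gamma)$. Adding $a_0\otimes\xi'$ to $S$, with $\xi'\perp\xi_0$, moves it in the direction $(0,\xi')$. Replacing $(S,\tau)$ by $(sS,s^2\tau)$ fixes $q$ and moves $y$ in the direction $(1,0)$. These directions span $\R^{1+n}$.

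Second, no nonzero linear functional $(\ell_1,\ell_2,\ell_3)$ annihilates $o(\omega)$ on an open set of parameters. For if
\[
\tau^{-2}\,\ell_1\xi\cdot S\xi+\tau^{-1}\ell_2\cdot S\xi+\ell_3:S=0
\]
on such a set, then the three terms vanish separately, which forces $\ell_1=0$, $\ell_2=0$ and $\ell_3=0$.

Let $N=2mn+m\ge n+2$, $r_1=\frac12$, and $r_j=j$ for $2\le j\le N$. Choose $\mu_j>0$ with $\sum_j\mu_j(r_j^2-1)=0$. By the first fact, there are $\omega_j$ arbitrarily close to $\omega_{r_j}$ such that $y(\omega_1),\dots,y(\omega_{N-1})$ span $\R^{1+n}$ and $\sum_j\mu_jy(\omega_j)=0$. Then $0$ is interior to the convex hull of the $y(\omega_j)$, and this property is open. By the second fact, we may move the $\omega_j$ slightly, one after another, so that in addition the $o(\omega_j)$ form a basis of $\M\times\R^m\times\M$.

It follows that $z^*$ is interior to the convex hull of the $2N$ points $k^\pm(\omega_j)$. To see this, let a linear functional be nonnegative on all the vectors $(\pm o(\omega_j),y(\omega_j))$. Averaging over the two signs shows that its $y$-part vanishes, and then its $o$-part vanishes too.

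Relabel these points as $k_i=(X_i,v_i,S_i,e_i,q_i)$, $1\le i\le2N$; note that $q_i=S_i^Tv_i$. The matrices $\pm r_ja_0\otimes\xi_0$ are distinct and independent of $\epsilon$. Fix $r_0>N|a_0|$ and cutoffs $\chi_i\in C_c^\infty(B_{r_0}(0))$ with disjoint supports, each equal to $1$ near one of these matrices. Define
\[
b(X)=\sum_i\chi_i(X)\Big[e_i-\tfrac12|v_i|^2-Q(X_i)+(S_i-LX_i):(X-X_i)+\tfrac\beta2|X-X_i|^2\Big].
\]
If the $\omega_j$ are close to the $\omega_{r_j}$ and $\beta$ is small, then $k_i\in K_{Q+b}$, and $\|b\|_{C^2}<\epsilon$ by (\ref{base}). The Hessian of $Q+b$ at $X_i$ is $L+\beta I$, so the first condition in (\ref{regular}) holds for all but finitely many $\beta$. The second holds because $\vartheta$ is close to $(r_j^2-1)-2r_j^2<0$. Thus the $k_i$ form a special $T_{2N}$-configuration with center $z^*$, and Lemma \ref{lem-star} applies.
\end{proof}

\section{The perturbations of $H$ and the construction of $\HH_0$}

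\begin{defn}
Let $\HH_0$ be the set of $H\in\HH$ for which some point $(0,0,0,d,0)$ with $d>0$ is stable for $H$ on some compact set $\Gamma\subset\M\setminus\{0\}$.
\end{defn}

\begin{pro}\label{pro-dense}
The set $\HH_0$ is open and dense in $\HH$.
\end{pro}

\begin{proof}
Openness follows from the definition of stability, because $\|\cdot\|_\Gamma$ is bounded by a multiple of the norm of $\HH$.

To prove density, let $H\in\HH$ and fix a unit vector $\xi$. The function $H(a\otimes\xi)/|a|^p$ is invariant under $a\mapsto2a$, so it attains a minimum $c>0$ at some $a_*\ne0$. Put $X_0=a_*\otimes\xi$ and $S_0=DH(X_0)$. The function $H(a\otimes\xi)-c|a|^p$ has a minimum at $a_*$, and therefore
\begin{equation}\label{eigen}
S_0\xi=\tau^2a_*\quad\mbox{with }\tau^2=pc|a_*|^{p-2},\qquad \A_H(X_0,\xi)>0 .
\end{equation}
Apply Proposition \ref{pro-quad} to $Q(X)=\frac12D^2H(X_0)[X,X]$, obtaining $\gamma$, $r_0$ and $b$. Let $\chi\in C_c^\infty(B_{2r_0}(0))$ equal $1$ near $\bar B_{r_0}(0)$. For small $\delta>0$, define
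\[
w(X_0+X)=\chi(X/\delta)\big[H(X_0)+S_0:X+Q(X)-H(X_0+X)\big]+\delta^2b(X/\delta)
\]
and
\[
\tilde H(X)=H(X)+\sum_{l\in\mathbb Z}2^{lp}\big[w(2^{-l}X)+w(-2^{-l}X)\big].
\]
The terms of the sum have disjoint supports. By Taylor's formula, $\|w\|_{C^2}\to0$ as $\delta,\epsilon\to0$. Hence $\tilde H$ belongs to $\HH$ and is as close to $H$ as we wish.

On the ball $\Gamma_+=\bar B_{\delta r_0}(X_0)$ we have
\[
\tilde H(X_0+X)=H(X_0)+S_0:X+\delta^2(Q+b)(X/\delta).
\]
Apply the maps (v), (iv) and (i) of Lemma \ref{lem-sigma}, in this order, with $R=\delta$, $\mu=\delta^2$ and velocity $v_*=\tau a_*$. We find that $z^+=(X_0,v_*,S_0,d,q_*)$ is stable for $\tilde H$ on $\Gamma_+$, where
\[
d=H(X_0)+\tfrac12|v_*|^2+\delta^2>0,\qquad q_*=S_0^Tv_*+\delta^2\gamma .
\]
Since $\tilde H$ is even, (iii) shows that $z^-=(-X_0,-v_*,-S_0,d,q_*)$ is stable for $\tilde H$ on $-\Gamma_+$.

By (\ref{eigen}), $z^+-z^-\in\Lambda$. Lemma \ref{lem-sigma}(b), applied to small translates of $[z^-,z^+]$, shows that $(0,0,0,d,q_*)$ is stable on $\Gamma=\Gamma_+\cup(-\Gamma_+)$. By (ii), so is $(0,0,0,d,-q_*)$. These two points also differ by a vector of $\Lambda$, so their midpoint is stable on $\Gamma$. Thus $\tilde H\in\HH_0$.
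\end{proof}

\begin{remk}\label{rem-sv}
Let $W$ be asymptotic to any $H\in\HH$, and let $\tilde H\in\HH_0$ be close to $H$. Take a smooth $\chi$ that vanishes on $B_1(0)$ and equals $1$ outside $B_2(0)$. For $r>0$, the function $\tilde W=W+\chi(X/r)(\tilde H-H)$ equals $W$ on $B_r(0)$, is asymptotic to $\tilde H$, and satisfies
\[
|D^2(\tilde W-W)(X)|\le C\|\tilde H-H\|\,|X|^{p-2}
\]
with $C$ independent of $r$. The construction above preserves smoothness.

For $m\ge3$, \v Sver\'ak \cite{Sv} gives a rank-one convex quartic polynomial $P$, with nonnegative leading part, that is not quasiconvex at $0$. Take $p=4$ and $W=P+\epsilon(|X|^2+|X|^4)$, with $\epsilon$ small and $r$ large. We obtain a smooth $\tilde W$ to which Theorem \ref{thm-1} applies, with $\A_{\tilde W}(X,\xi)\ge\epsilon(1+|X|^2)I$ and $\tilde W^{qc}(0)<\tilde W(0)$.
\end{remk}

\section{The energy levels of $\Sigma_W$ and proofs of the main theorems}

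From now on $W$ is asymptotic to some $H\in\HH_0$. In particular,
\begin{equation}\label{growth}
c|X|^p-C\le W(X)\le C(1+|X|^p),\qquad |DW(X)|\le C(1+|X|^{p-1}).
\end{equation}
We write $p'=p/(p-1)$ and $[X,S,e]=(X,0,S,e,0)$. The first lemma bounds the excess energy that is needed to pay for an error in the stress.

\begin{lem}\label{lem-cost}
There is $C_0>0$ such that $[X,DW(X)+s,W(X)+h]\in\Sigma_W$ whenever
\begin{equation}\label{cost}
h>C_0\big((1+|X|)|s|+|s|^{p'}\big).
\end{equation}
\end{lem}

\begin{proof}
For $R=2^l$, let $F(X)=R^{-p}W(RX)$. As $l\to\infty$, these functions converge to $H$ in $C^2$ on compact subsets of $\M\setminus\{0\}$. Hence there are $d,\rho>0$ and $R_*\ge1$ such that $B_{3\rho}([0,0,d])\subset\Sigma_F$ for all $R=2^l>R_*$.

For $s\in\M$ with columns $s_j$, and $f\in\R^n$, let $\|(s,f)\|=\sum_j(|s_j|+|f_j|)$. Consider the bounded open set
\[
\mathcal C=\big\{k+(0,0,s,h,f):\ k\in K_F,\ |k|<\rho,\ 0<h<d,\ \|(s,f)\|<\rho h/d\big\}.
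\]
Let $V$ be a reducible set containing $B_{2\rho}([0,0,d])$. We claim that $U=V\cup\mathcal C$ is reducible.

Suppose first that $(s_j,f_j)\ne0$ for at most one $j$. Since $n\ge2$, the vector $\lambda=(0,0,s,h,f)$ then has the form (\ref{cone}), with $a=0$, $\tau=0$ and $\xi$ a coordinate vector. The points $k+\theta\lambda$ lie in $\mathcal C$ for $0<\theta<d/h$, and in $V$ for $\theta=d/h$. By Lemma \ref{lem-phi}(a),(d), $\Phi_U$ vanishes on this segment. A general pair $(s,f)$ is a convex combination of such pairs with the same norm. Since all vectors $(0,0,B,0,g)$ belong to $\Lambda$, the function $\Phi_U$ is convex in $(s,f)$, and the claim follows. Thus $\mathcal C\subset\Sigma_F$.

By (\ref{growth}), after increasing $R_*$, there is $\rho_1>0$ independent of $R$ such that $|k_F(X,0)|<\rho$ for $|X|<\rho_1$. Now use Lemma \ref{lem-sigma}(c)(v) with $\mu=R^p$. It shows that $[X,DW(X)+s,W(X)+h]\in\Sigma_W$ if, for some $R=2^l>R_*$,
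\begin{equation}\label{scale}
|X|<\rho_1R,\qquad 0<h<dR^p,\qquad nR|s|<\rho h/d .
\end{equation}
Assume (\ref{cost}), let $R_1=\max\{R_*,|X|/\rho_1,(h/d)^{1/p}\}$, and choose $R=2^l\in(R_1,2R_1]$. The first two conditions in (\ref{scale}) hold, and
\[
R|s|\le2h\big((R_*+\rho_1^{-1})C_0^{-1}+d^{-1/p}C_0^{-1/p'}\big).
\]
So the third holds as well if $C_0$ is large.
\end{proof}

\begin{pro}\label{pro-low}
Let $A\in\M$ and $e_*>W^{qc}(A)$. Then there is $\bar S\in\M$ such that $[A,\bar S,e]\in\Sigma_W$ for all $e\ge e_*$.
\end{pro}

\begin{proof}
{\bf Step 1: A pattern of low energy.} By (\ref{growth}), the functional $J(\varphi)=\int_{\TT^n}W(A+D\varphi)$ is $C^1$ and coercive on the maps of mean zero in $W^{1,p}(\TT^n;\R^m)$, and its infimum is $W^{qc}(A)$. Ekeland's principle \cite{Ek} states that a $C^1$ functional bounded below on a Banach space has a minimizing sequence along which its derivative tends to $0$. Let $\varphi_j$ be such a sequence. By density we may take the $\varphi_j$ smooth. The fields $X_j=A+D\varphi_j$ are bounded in $L^p$.

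By the Hahn-Banach theorem, $DW(X_j)$ is within $\|J'(\varphi_j)\|$ of a divergence-free field in $L^{p'}$. Mollifying, we obtain smooth $S_j$ with $\dv S_j=0$ and $s_j=S_j-DW(X_j)\to0$ in $L^{p'}$. By H\"older's inequality,
\[
\int_{\TT^n}\Big[W(X_j)+C_0\big((1+|X_j|)|s_j|+|s_j|^{p'}\big)\Big]\to W^{qc}(A).
\]
Fix a large $j$. Choose a smooth periodic function $w$, strictly larger than this integrand, whose mean $\bar w$ is less than $e_*$. Let $\bar S$ be the mean of $S_j$, and put
\[
z_1=[A,\bar S,\bar w],\qquad \pi=[D\varphi_j,S_j-\bar S,w-\bar w],\qquad \e=[0,0,1].
\]
By Lemma \ref{lem-pattern}(c), $\pi$ is a pattern. By Lemma \ref{lem-cost}, for every sufficiently large $\sigma_*$ the compact set
\begin{multline*}
\mathcal K=\{z_1+\sigma\e+\pi(x):\ x\in\TT^n,\ 0\le\sigma\le\sigma_*+3\}\\
\cup\{z_1+\sigma\e+\theta\pi(x):\ x\in\TT^n,\ \sigma_*\le\sigma\le\sigma_*+3,\ 0\le\theta\le1\}
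\end{multline*}
lies in $\Sigma_W$. In other words, the full pattern is allowed at low energy, and it can be cut off at high energy.

Choose $r>0$ and a reducible set $V$ containing the closed $r$-neighborhood of $\mathcal K$. Let
\[
\mathcal N=\{z_1+\sigma\e+y:\ 0<\sigma<\sigma_*+3,\ y\perp\e,\ |y|<r\},\qquad U=V\cup\mathcal N .
\]
Since $\sigma_*$ is arbitrarily large, it suffices to prove that $U$ is reducible. Fix $z=z_1+\sigma\e+y\in\mathcal N$. If $\sigma\ge\sigma_*$, then $z\in V$; so assume $\sigma<\sigma_*$.

{\bf Step 2: Collecting energy in a thin shell.} Let $h=\sigma_*+2-\sigma$ and $0<\kappa<\min\{\sigma,1\}$. For $0<\delta<\frac14$, consider the shell
\[
\Delta_\delta=\{(x,t):\ 1-\delta\le|(x,t)|\le1+\delta\}.
\]
Let $\beta$ be a smooth function of $|(x,t)|$ with $0\le\beta\le1$, equal to $1$ on $\Delta_\delta$ and supported in $\Delta_{2\delta}$. Fix a radial $\alpha\in C_c^\infty(\R^n)$, supported in the unit ball, with $\alpha\ge0$ and $\int\alpha=1$. Set
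\[
\eta(x,t)=h\Big(\beta(x,t)-\alpha(x)\int_{\R^n}\beta(x',t)\,dx'\Big).
\]
The measures of the time slices of $\Delta_{2\delta}$ tend to $0$ uniformly as $\delta\to0$. Hence, for small $\delta$,
\begin{equation}\label{shell}
-\kappa\le\eta\le h\ \mbox{ everywhere},\qquad \eta\ge h-\kappa\ \mbox{ on }\Delta_\delta .
\end{equation}
The field $\Theta(x,t)=x\int_0^1\eta(sx,t)s^{n-1}ds$ is smooth and satisfies $\dv\Theta=\eta$. It has compact support in $(-2,2)^{n+1}$, because $\eta$ is radial in $x$ and has integral zero for each $t$. Therefore
\[
\zeta^0(x,t)=(0,0,0,\eta,M^{-1}\Theta_t)(x,t/M)
\]
belongs to $\T(\Omega)$, where $\Omega=(-2,2)^n\times(-2M,2M)$. Take $M$ so large that the last component of $\zeta^0$ has norm less than $r-|y|$. By (\ref{shell}), the range of $z+\zeta^0$ is a compact subset of $\mathcal N$. Moreover, $\sigma+\eta>\sigma_*$ on the shell.

{\bf Step 3: Inserting the pattern.} Let $0\le\chi\le1$ be smooth, with $\chi=1$ for $|(x,t/M)|\le1-\delta$ and $\chi=0$ for $|(x,t/M)|\ge1+\delta$. Consider the field $z+\zeta^0+\chi\,\pi(\nu x)$. Where $\chi=0$, it lies in a fixed compact subset of $\mathcal N$. Where $\chi>0$, either $\chi=1$ or $(x,t/M)\in\Delta_\delta$, and in both cases it lies within distance $r$ of $\mathcal K$.

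By Lemma \ref{lem-pattern}(a), for large $\nu$ the field $z+\zeta^0+\zeta_\nu$ takes values in $U$, and it takes values in $V$ on the set $\{|(x,t/M)|<\frac12\}$. This set occupies a fraction $c_n>0$ of $\Omega$ that depends only on $n$. Since $\Phi_U=0$ on $V$, Lemma \ref{lem-phi}(c) gives
\[
\Phi_U(z)\le(1-c_n)\sup_U\Phi_U .
\]
The supremum is finite and $z$ is arbitrary, so $\Phi_U\equiv0$.
\end{proof}

In the two proofs below we apply Proposition \ref{pro-exact} on $\Omega=(0,1)^n\times(0,T)$ and extend $\zeta$ periodically in $x$. Being a weak limit of elements of $\T(\Omega)$, such a field satisfies
\begin{equation}\label{limit}
\int_\Omega(\varphi_t\cdot\phi_t-B:D\phi)=0,\qquad \int_\Omega(\eta\psi_t-g\cdot D\psi)=0
\end{equation}
for all $\phi,\psi$ smooth on $\bar\Omega$. It also satisfies $\int\eta\,dx=0$ for a.e.\ $t$.

\begin{proof}[Proof of Theorem \ref{thm-1}]
The set $\HH_0$ is open and dense by Proposition \ref{pro-dense}.

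For (a), apply Proposition \ref{pro-low} with $e_*=e(T)$, and then Proposition \ref{pro-exact} with $\bar z=[A,\bar S,e(t)]$. We obtain infinitely many Lipschitz maps $u=Ax+\varphi$ with $u(\cdot,0)=Ax$ and
\[
DW(Du)=\bar S+B,\qquad E=e(t)+\eta,\qquad DW(Du)^Tu_t=g\qquad\mbox{a.e.}
\]
By (\ref{limit}), equation (\ref{weak}) holds, and the left side of (\ref{entropy}) equals
\[
\int_0^T\!\!\int_{\TT^n}e(t)\psi_t+W(A)\int_{\TT^n}\psi(\cdot,0).
\]
This is nonnegative because $e$ is nonincreasing and $e(0)\le W(A)$. It vanishes if $e\equiv W(A)$. Since $\int E\,dx=e(t)$ for a.e.\ $t$, part (a) follows.

For any entropy solution, (\ref{qc}) and (\ref{entropy}) with $\psi=\psi(t)$ give
\[
W^{qc}(A)+\frac12\int_{\TT^n}|u_t|^2\le\int_{\TT^n}E\le W(A)\qquad\mbox{for a.e.\ }t .
\]
If $W^{qc}(A)=W(A)$, then $u_t=0$ and $u\equiv Ax$, so (b) and (c) hold. If $W^{qc}(A)<W(A)$, they follow from the first inequality and from (a) with constant $e$.
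\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
By Proposition \ref{pro-low} and the openness of $\Sigma_W$, each point of $\TT^n$ has a neighborhood on which $[Du_0(x),S,W(Du_0(x))]\in\Sigma_W$ for some constant matrix $S$. By Lemma \ref{lem-sigma}(b), the set of admissible $S$ is convex for each $x$. A partition of unity therefore gives a smooth periodic $S(x)$ for which the inclusion holds everywhere. By Lemma \ref{lem-sigma}(c)(i),
\[
(Du_0,v_0,S,E_0,S^Tv_0)\in\Sigma_W\quad\mbox{on }\TT^n .
\]
Define
\[
\bar u=u_0+tv_0+\tfrac12t^2\dv S,\qquad \bar q=S^Tv_0,\qquad \bar e=E_0+t\dv\bar q .
\]
Then $\bar u_{tt}=\dv S$ and $\bar e_t=\dv\bar q$. The continuous field $\bar z=(D\bar u,\bar u_t,S,\bar e,\bar q)$ takes values in $\Sigma_W$ on $\TT^n\times[0,T]$ if $T$ is small. By Proposition \ref{pro-exact} and (\ref{limit}), there are infinitely many maps $u=\bar u+\varphi$ that satisfy (\ref{weak}), and (\ref{entropy}) with equality.
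\end{proof}

\begin{remk}\label{rem-fi}
Let $m\ge2$, and suppose that $W(RX)=W(X)$ for all $R\in SO(m)$. Then $SX^T$ is symmetric on $K_W$. For $\zeta\in\T(\Omega)$, the matrix $\int B\,D\varphi^T=\int\varphi_t\otimes\varphi_t$ is symmetric as well. Hence $SX^T$ is symmetric on the open set $\Sigma_W$, which must therefore be empty. This is why frame-indifferent energies are not covered. Conti, Dolzmann \& Dondl \cite{CDD} have constructed a frame-indifferent rank-one convex function in three dimensions that is not quasiconvex. We leave open whether Theorem \ref{thm-1} extends to such energies; a proof along the present lines would have to keep the symmetry of $SX^T$ at every stage.
\end{remk}

\end{document}
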